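\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round,authoryear]{natbib}

\title{An integral test for amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{conjecture}[maintheorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{example*}{Example}
\newtheorem*{question*}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
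\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly how much local complexity a Schreier graph can have
while still forcing the group to be amenable. Consider faithful actions whose
Schreier graph is doubling and has $O(P(r))$ different balls of radius $r$.
Under a monotonicity assumption on $P$, all groups with such an action are
amenable if and only if $\sum r/P(r)=\infty$. The proof is based on two
renormalization inequalities, in which successive scales add like resistors
in series.
\end{abstract}

\section{Introduction}

Many groups at the border of amenability consist of permutations of a graph
that are defined by local rules. The graph is usually much easier to
understand than the group, and one would like to read amenability from it.
The goal of this paper is to find the precise point at which a count of local
patterns stops implying amenability.

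Groups of this kind include the following.
\begin{description}
\item{\it Groups acting on rooted trees}, through their Schreier graphs. For
automaton groups, amenability was proved for linear activity by \citet{AAV13}
and for quadratic activity by \citet{AAV25}.
\item{\it Topological full groups of subshifts.} For minimal subshifts over
$\Z$ these are amenable \citep{JM}. Over $\Z^2$ they can contain free groups
\citep{EM}.
\item{\it Groups of tilings}, such as the Penrose tiling group of \citet{CJN}.
\end{description}

A {\bf labelled graph} $\Gamma$ is a countable graph, not necessarily
connected, whose vertices and oriented edges carry labels from a finite set.
We require that the edges leaving a vertex have distinct labels, and that the
label of an edge determines that of its reverse. Schreier graphs are examples.
The {\bf complexity} $p(r)$ is the number of isomorphism classes of rooted
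labelled balls $B(x,r)$. The graph is {\bf doubling} if
$|B(x,2r)|/|B(x,r)|$ is bounded. The {\bf full group} of $\Gamma$ consists of
the permutations that move each vertex a bounded distance, by a rule depending
only on a ball of bounded radius around it. A group acting faithfully on a set
is contained in the full group of its Schreier graph.

\citet{MB} proved that $\Z$-subshifts with $p(r)=o(r^2/\log^2r)$ and no
isolated periodic points have amenable full groups, and asked the following
for $\Z$-subshifts.

\begin{question*}
How slowly can the complexity grow if the full group is not amenable?
\end{question*}

We answer this for doubling graphs.

\begin{maintheorem}\label{T:main}
Let $P(r)=r^2h(r)\log r$, where $h\ge1$ is non-decreasing.
\begin{enumerate}
\item[(a)] If $\sum_{r\ge2} r/P(r)=\infty$, then every doubling labelled graph
of complexity $O(P)$ has an amenable full group.
\item[(b)] If $\sum_{r\ge2} r/P(r)<\infty$, then some finitely generated
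non-amenable group has a faithful transitive action whose Schreier graph is
doubling and has complexity $O(P)$.
\end{enumerate}
\end{maintheorem}

Thus complexity $r^2\log r\log\log r$ forces amenability, while
$r^2\log r(\log\log r)^{1+\eps}$ does not. The series is the one in the volume
test for recurrence that goes back to \citet{NW}, with the number of balls in
place of their size.

\begin{example*}
Consider a subshift over $\Z^d$ with a dense set of free orbits. Take
countably many such orbits with dense union, each viewed as a labelled copy of
$\Z^d$. The topological full group embeds in the full group of this graph. So
it is amenable as soon as the number of patterns on a ball of radius $r$ is as
in (a). The same applies to planar self-similar tilings of finite local
complexity, including the Penrose tilings. There a disc of radius $r$ lies in
an inflation, with $O(r^2)$ tiles, of one of finitely many patches, so
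$p(r)=O(r^2)$.
\end{example*}

The groups in (b) belong to a family $G_\omega$ of groups acting on rooted
trees, defined in Section~\ref{s:trees}. The parameter
$\omega=(q_1,q_2,\dots)$ is a sequence in $\{3,4\}$ that takes both values
infinitely often. Each $G_\omega$ is generated by two finite subgroups. We
write $\gap(G_\omega)$ for the bottom of the spectrum of the associated
Laplacian on $\ell^2(G_\omega)$. In this family the test needs no regularity
assumption, and it gives the size of the gap.

\begin{maintheorem}\label{T:family}
Let $\beta_j=q_1\cdots q_j/3^j$. Up to absolute constant factors,
$\gap(G_\omega)$ equals $\big(\sum_{j\ge0}1/\beta_j\big)^{-1}$. In particular,
$G_\omega$ is amenable if and only if $\sum1/\beta_j=\infty$.
\end{maintheorem}

Earlier amenability proofs in this area mostly follow one of two routes. One
shows that a random walk has zero asymptotic entropy
\citep{BV,Kai,AAV13,MB,MBNZ}. The other uses recurrence of the orbits of
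finitely many singular points \citep{JM,JNS,AAV25}. We estimate the spectral
radius directly, and assume nothing about singularities.

The work closest to part (a) is \citet{OAI}, where a particular group of
polygon exchanges is shown to be amenable. From it we take the idea of
absorbing a displacement into a random field whose correlations are averaged
over many scales. Related Hilbert--Schmidt estimates go back to \citet{Voi}.
Averaging over scales has a cost, since the covariance of the field is not
invariant, and near the threshold this cost is too high. Our main observation
is that the covariance is itself a slowly varying function on a graph that
locally looks like $\Gamma$. Its cost is therefore of the same kind as the one
we started with, and it can be passed down to smaller scales. We call this
step {\bf descent}.

Theorem~\ref{T:family} compares a group with its group of sections, as in
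\citet{BV} and \citet{AAV13}. The groups are iterated wreath products in the
manner of \citet{Wil}, and the lower bound is a variant of the Schur
complement method of \citet{BG}.

Our results have two limitations. Part (a) uses both doubling and the
monotonicity of $h$. The graphs in part (b) are not copies of $\Z^d$, so for
subshifts we obtain only the amenable half of the test.

\begin{conjecture}
Every labelled graph of polynomial growth with $\sum r/p(r)=\infty$ has an
amenable full group. The examples in Theorem~\ref{T:main}(b) can be found
inside full groups of $\Z$-subshifts of complexity $O(P)$.
\end{conjecture}

\paragraph{Organization.}
Sections~\ref{s:graphs} and~\ref{s:aff} contain the setup.
Section~\ref{s:maps} bounds the spectral radius in terms of a slowly varying
function. Section~\ref{s:descent} is devoted to descent, and
Theorem~\ref{T:main}(a) is proved in Section~\ref{s:div}. The last two
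sections can be read independently of Sections~\ref{s:aff}--\ref{s:div}. They
introduce $G_\omega$ and prove Theorems~\ref{T:family} and~\ref{T:main}(b).

\section{Labelled graphs and their groups}\label{s:graphs}

\paragraph{Basic definitions.}
Let $X$ be the vertex set of $\Gamma$, and $d$ the graph distance. The
{\bf $r$-type} of $x$ is the isomorphism class of the rooted labelled subgraph
induced on $B(x,r)$. An isomorphism between connected labelled subgraphs is
determined by the image of one vertex. So if $x,y$ have the same $r$-type,
there is a unique isomorphism $\iota_{xy}:B(x,r)\to B(y,r)$ taking $x$ to $y$.

A permutation $g$ of $X$ has {\bf range} $\ell$ if $d(x,gx)\le\ell$ for all
$x$, and $\iota_{xy}(gx)=gy$ whenever $x,y$ have the same $\ell$-type. Ranges
add under products, and $g^{-1}$ has range $2\ell$. The full group is the
group of permutations of finite range.

Until the end of Section~\ref{s:div}, the graph $\Gamma$ is doubling, $S$ is a
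finite symmetric set of permutations of range $\ell\ge1$, and
$G=\langle S\rangle$. It suffices to prove amenability of such groups $G$.
Positive constants $c,C$ may depend on $\Gamma$, $S$ and the bound
$p=O(P)$, and may change from line to line.

\paragraph{Addresses.}
Fix an integer scale $t\ge1$ and write $V(y)=|B(y,t)|$. Doubling gives
\begin{equation}\label{e:doubling}
\sum_{y\in B(x,t/2)}\frac1{V(y)}\ge c,\qquad
\sum_{y\in B(x,4t)}\frac1{V(y)}\le C.
\end{equation}
Let $\T$ be the set of $8t$-types, and choose a vertex $y_\tau$ of each type
$\tau$. The group acts on $\T\times X$ through the second coordinate. If $y$
has type $\tau$ and $d(x,y)\le4t$, the {\bf address} of $x$ as seen from $y$ is
\[
\ad(x,y)=(\tau,\iota_{yy_\tau}(x))\in\T\times X .
\]
There are finitely many addresses. Any two of $x$, $y$, $\ad(x,y)$ determine
the third. Indeed, if $\ad(x,y)=\ad(x,y')$, then $\iota_{yy'}$ fixes $x$, so
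$y=y'$. If $g$ has range $t$ and $d(x,y)\le3t$, then
\begin{equation}\label{e:equiv}
\ad(gx,y)=g\ad(x,y).
\end{equation}
We identify functions $\T\times X\to\R$ with functions $X\to\R^\T$.

\paragraph{Coherent tuples.}
Let $G$ act diagonally on $X^k$. Join two tuples by an edge if one is obtained
from the other by following edges with one common label in all coordinates. We
use $d$ and $B$ for this graph as well. A tuple $x=(x_1,\dots,x_k)$ is
{\bf $r$-coherent} if its coordinates have the same $r$-type. In that case
\[
u\mapsto(\iota_{x_1x_1}(u),\dots,\iota_{x_1x_k}(u))
\]
is a bijection from $B(x_1,r)$ to $B(x,r)$, and is an isometry on
$B(x_1,r/2)$. Points at distance $s\le r$ from $x$ are $(r-s)$-coherent. If
$g$ has range $s\le r$, then $d(x,gx)\le s$. So near a coherent tuple, the
graph and the action look just as they do in $\Gamma$.

\section{Affinity and smooth functions}\label{s:aff}

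The {\bf affinity} of two probability measures is
$\Aff(\nu,\nu')=\int\sqrt{d\nu\,d\nu'}$. It does not decrease when both are
pushed forward by the same map.

Let $\gamma_0$ be the standard Gaussian product measure on a countable power
of $\R$. We write $N(\Phi,\Sigma)$ for the Gaussian measure with mean $\Phi$
and covariance $\Sigma$. We always assume that $\Sigma\ge I$, and that $\Phi$
and $\Sigma-I$ involve only finitely many coordinates. The Hilbert--Schmidt
norm is denoted by $\|\cdot\|_2$.

\begin{lemma}\label{L:gauss}
Let $\nu=N(\Phi,\Sigma)$ and $\gamma=N(\Psi,I)$.
\begin{enumerate}
\item[(a)] $\Aff(N(\Psi+v,I),\gamma)=\exp(-\|v\|^2/8)$.
\item[(b)] $\Aff(N(\Phi+v,\Sigma'),\nu)\ge
\exp\big(-\frac14\|\Sigma'-\Sigma\|_2^2-\frac14\ip{\Sigma^{-1}v}{v}\big)$.
\item[(c)] If $M=1+\|\Phi-\Psi\|^2+\tr(\Sigma-I)$ and $u\ge1$, then
$\nu(\log\frac{d\nu}{d\gamma}>CMu)\le e^{-u}$.
\end{enumerate}
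\end{lemma}

\begin{proof}
Part (a) is a Gaussian integral. By Jensen's inequality, $-2\log\Aff$ is at
most the relative entropy. In (b) the relative entropy is
$\frac12\ip{\Sigma^{-1}v}{v}$ plus that of $N(0,\Sigma')$ with respect to
$N(0,\Sigma)$. Adding to the latter the relative entropy in the opposite
direction gives
\[
\tfrac12\tr\big((\Sigma'-\Sigma)\Sigma^{-1}(\Sigma'-\Sigma)\Sigma'^{-1}\big)
\le\tfrac12\|\Sigma'-\Sigma\|_2^2 .
\]
For (c), write a sample of $\nu$ as $\Phi+\Sigma^{1/2}Z$ with $Z$ standard,
and let $\theta=\Phi-\Psi$. Then
\[
\log\tfrac{d\nu}{d\gamma}\le\tfrac12\|\theta\|^2+\ip{\Sigma^{1/2}\theta}{Z}
+\tfrac12\ip{(\Sigma-I)Z}{Z}.
\]
Since $\|\Sigma^{1/2}\theta\|\le M$ and $\tr(\Sigma-I)\le M$, the right side
divided by $4M$ has an exponential moment bounded by an absolute constant.
Markov's inequality completes the proof.
\end{proof}

The group acts on functions by $(g\Psi)(x)=\Psi(g^{-1}x)$.

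\begin{definition}
A function $\Psi:X^k\to\R^N$ is {\bf $(\kappa,r)$-smooth} if its support is a
finite set of $r$-coherent tuples, and there is a function $w\ge0$ on $X^k$
with $\sum w\le\kappa$ such that
\[
|\Psi(x)-\Psi(x')|\le d(x,x')\sqrt{w(z)}
\qquad\text{for all $z$ and all }x,x'\in B(z,r).
\]
We call $w$ a {\bf majorant} of $\Psi$, and $\sum w$ its {\bf mass}.
\end{definition}

No constant below depends on $k$ or $N$. Let $g_n$ be the product of $n$
independent uniform elements of $S$. For $r\ge8\ell$ let
$n(r)=2\lfloor r/(8\ell)\rfloor$, so that $g_{n(r)}$ and its inverse have
range $r/4$. Define the {\bf rate}
\[
\I(\Psi,r)=-\frac1n\log\E\exp\big(-\|g_n\Psi-\Psi\|^2/8\big),\qquad n=n(r).
\]

Let $G$ act on $(\R^N)^{X^k}$ by permuting coordinates. The average
$\mathcal P$ of the elements of $S$ is a self-adjoint contraction of
$L^2(\gamma_0)$ that preserves positivity. If $F=\sqrt{d\nu/d\gamma_0}$, then
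\begin{equation}\label{e:koopman}
\ip{\mathcal P^nF}{F}=\E\Aff(g_n\nu,\nu).
\end{equation}
For any $F$ with $\|F\|\le1$ and any even $n\ge m$, Jensen's inequality for
the spectral measure gives
\begin{equation}\label{e:jensen}
\ip{\mathcal P^nF}{F}\ge|\ip{\mathcal P^mF}{F}|^{n/m}.
\end{equation}
If $\Psi$ is $(\kappa,r)$-smooth, then $\|s\Psi-\Psi\|^2\le\ell^2\kappa$ for
$s\in S$. Taking $\nu=N(\Psi,I)$ and $m=1$, we get
\begin{equation}\label{e:trivial}
\I(\Psi,r)\le\ell^2\kappa/8.
\end{equation}

\section{Random maps and the spectral radius}\label{s:maps}

Let $\rho(G)$ be the norm of the average of $S$ on $\ell^2(G)$. By the theorem
of \citet{Kes}, $G$ is amenable if and only if $\rho(G)=1$. We also use the
standard fact that if $G$ acts on a set with amenable stabilizers, then the
average of $S$ has norm at most $\rho(G)$ on $\ell^2$ of that set.

\begin{proposition}\label{P:maps}
For every integer $r\ge8\ell$ there is a $(\kappa,r)$-smooth function $\Psi$
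on $X$ such that
\[
-\log\rho(G)\le\I(\Psi,r),\qquad
\kappa=C\,\frac{p(12r)\,(1+\log p(12r))}{r^2}.
\]
\end{proposition}

\begin{proof}
Let $G$ act by $f\mapsto f\circ g^{-1}$ on the maps $f:X\to X$ of bounded
displacement. The stabilizer of $f$ preserves each fibre of $f$, and the
fibres have bounded size. So the stabilizer embeds in a power of a finite
group, and is locally finite. Consequently, for any finitely supported law
$\nu$ on these maps,
\begin{equation}\label{e:kesten}
\rho(G)^n\ge\E\Aff(g_n\nu,\nu).
\end{equation}

We construct $\nu$ by correlated sampling, in the spirit of \citet{KT}. Use
addresses at scale $t=r$. The {\bf list} of $x$ is
$N_x=\{\ad(x,y):y\in B(x,4r)\}$. It depends only on the $12r$-type of $x$.
Let $\lambda$ be a finite measure on addresses that charges every list, and
choose addresses one at a time as follows. Call a list open if none of its
members has been chosen. Let $A_j$ be the union of the lists that are open
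before step $j$, and choose the $j$th address from $A_j$ with probability
proportional to $\lambda$. Stop when no list is open. Put $f(x)=y$ if
$\ad(x,y)$ is the first chosen member of $N_x$. Let $\nu_\lambda$ be the law
of $f$.

We take
\[
\lambda(\tau,u)=\frac{(1-d(u,y_\tau)/r)_+^2}{V(y_\tau)}.
\]
Suppose that $g$ and $g^{-1}$ have range $r/4$, and let $\lambda'=g\lambda$.
By \eqref{e:equiv}, an address $\alpha\in\supp\lambda$ lies in $N_x$ if and
only if $g\alpha\in N_{gx}$. Hence $g\nu_\lambda=\nu_{\lambda'}$. Put
\[
\bar\lambda=\sqrt{\lambda\lambda'},\qquad
\delta=\tfrac12\big\|g\sqrt\lambda-\sqrt\lambda\big\|^2 .
\]
Then $\sqrt{\lambda(A)\lambda'(A)}\le\bar\lambda(A)+\delta$ for every set $A$.
Also $\bar\lambda(N_x)\ge c$ for every $x$, by \eqref{e:doubling}.

A sequence of addresses $\alpha_j$ has probability
$\prod_j\lambda(\alpha_j)/\lambda(A_j)$. The affinity of the laws of $f$ is at
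least that of the laws of this sequence. Writing $\bar\E$ for expectation when
the procedure is run with $\bar\lambda$, we obtain
\[
\Aff(\nu_{\lambda'},\nu_\lambda)
\ge\bar\E\prod_j\frac{\bar\lambda(A_j)}{\bar\lambda(A_j)+\delta}
\ge\exp\Big(-\delta\,\bar\E\sum_j\frac1{\bar\lambda(A_j)}\Big).
\]
At step $j$ each open list is closed with probability at least
$c/\bar\lambda(A_j)$. If $U$ lists are open, then $1+\frac12+\dots+\frac1U$
therefore drops by at least $c/\bar\lambda(A_j)$ in conditional expectation.
So the last expectation is at most $C(1+\log p(12r))$. By \eqref{e:kesten},
the required inequality holds for
\[
\Psi=C\sqrt{1+\log p(12r)}\,\sqrt\lambda .
\]
Finally, $\sqrt\lambda$ has the majorant
$w(z)=r^{-2}\sum_\tau 1_{\{d(z,y_\tau)\le2r\}}/V(y_\tau)$, whose mass is at
most $Cp(8r)/r^2$.
\end{proof}

\section{Descent}\label{s:descent}

The mass in Proposition~\ref{P:maps} is large. We now trade radius for mass,
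while almost preserving the rate. For powers of two $a,b$ with $4a\le b$,
define the {\bf resistance}
\[
R(a,b)=\sum_t\frac{t^2}{p(8t)},
\]
where $t$ runs over the powers of two in $[4a,b]$.

\begin{proposition}[Descent]\label{P:descent}
Let $\Psi$ be $(\kappa,r)$-smooth, with $\kappa>0$. Suppose that $a\ge8\ell$
and $100b\le r$, and let $R=R(a,b)$. Then there is a
$(\kappa^\flat,a)$-smooth function $\Psi^\flat$ such that
\[
\kappa^\flat=C\Big(\frac{\kappa^2}{R}\Big)^{1/3},\qquad
\I(\Psi,r)\le\I(\Psi^\flat,a)+\frac Ca+\frac{Cab^2}{r}\Big(1+\kappa+\frac1R\Big).
\]
\end{proposition}

We first treat a single scale $t\in[4a,b]$. An operator on
$\ell^2(X^k;\R^N)$ is identified with its kernel, a function
$X^{2k}\to\R^{N\times N}$. Conjugation by $g$ then becomes the usual action on
functions, and $\|\cdot\|_2$ becomes the $\ell^2$ norm.

\begin{lemma}\label{L:scale}
There are finitely supported functions $\Psi_t:X^k\to\R^N$ and
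$\Xi_t:X\to\R^\T$, and an operator
$W_t:\ell^2(\T\times X)\to\ell^2(X^k;\R^N)$, with the following properties.
\begin{enumerate}
\item[(a)] $\|\Psi_t-\Psi\|^2\le t^2\kappa$, and $\Xi_t$ is
$(C\kappa,a)$-smooth.
\item[(b)] If $g$ and $g^{-1}$ have range $t$, then
$g\Psi_t-\Psi_t=W_t(g\Xi_t-\Xi_t)$.
\item[(c)] The kernel of $A_t=W_tW_t^*$ is supported on finitely many
$a$-coherent tuples, and $\tr A_t\le Cp(8t)$.
\item[(d)] There is a positive semidefinite scalar kernel $K_t$ on $X^k$, with
non-negative entries, such that $\tr K_t\le Cp(8t)$, $\|K_t\|\le C$, and $A_t$
is $CK_t(z)/t$-Lipschitz on $B(z,a)$ for every $z\in X^{2k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $X$, let $\phi(x,\cdot)$ be the probability measure proportional to
$y\mapsto(1-d(x,y)/t)_+/V(y)$. By \eqref{e:doubling}, the normalizing factor
lies between $c$ and $C$, and changes by at most $C/t$ along an edge. Hence
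\begin{equation}\label{e:lip}
|\phi(x,y)-\phi(x',y)|\le\frac{C\,d(x,x')}{tV(y)}.
\end{equation}
Moreover $\phi(x,y)=\phi(u,y_\tau)$ when $\ad(x,y)=(\tau,u)$.

Tuples within distance $20t$ of $\supp\Psi$ are $80t$-coherent. For such
tuples $x,y$ with $d(x,y)\le4t$, we define the type of $y$, and $V(y)$,
$\ad(x,y)$ and $\phi(x,y)$, through the first coordinates. All kernels below
are set to zero on other pairs. Any two of $x,y,\ad(x,y)$ still determine the
third, and \eqref{e:doubling} and \eqref{e:equiv} still apply.

Let $w$ be a majorant of $\Psi$. Let $m(\tau)$ be the sum of $w(y)$ over these
tuples $y$ of type $\tau$, and write $m(y)=m(\tau)$. Put
$\chi(s)=\min(1,(3-s)_+)$ and
\begin{align*}
\Psi_t(x)&=\sum_y\phi(x,y)\Psi(y),&
\Xi_t(\tau,u)&=t\sqrt{m(\tau)V(y_\tau)}\,\phi(u,y_\tau),\\
Q(x,y)&=\chi\Big(\frac{d(x,y)}t\Big)\frac{\Psi(y)-\Psi(x)}{t\sqrt{m(y)V(y)}},&
(W_t\zeta)(x)&=\sum_y\zeta(\ad(x,y))\,Q(x,y).
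\end{align*}
If $m(y)=0$, then $\Psi$ is constant on $B(y,r)$, and we read $0/0$ as $0$.

(a) We have $|\Psi_t(x)-\Psi(x)|\le t\sqrt{w(x)}$. By \eqref{e:lip}, the
function $\Xi_t$ has the majorant
$C\sum_\tau m(\tau)1_{\{d(z,y_\tau)\le2t\}}/V(y_\tau)$, of mass at most
$C\kappa$.

(b) Both sides vanish at distance more than $2t$ from $\supp\Psi$. At any
other $x$, the left side equals
\[
\sum_y\big(\phi(g^{-1}x,y)-\phi(x,y)\big)\big(\Psi(y)-\Psi(x)\big).
\]
Only $y\in B(x,2t)$ contribute, and there $\chi=1$. By \eqref{e:equiv}, this
sum is the right side.

(c), (d) Let $e(y)=\sqrt{w(y)/(m(y)V(y))}$ for $y$ within distance $3t$ of
$\supp\Psi$, and $e(y)=0$ otherwise. On $B(y,4t)$ the function $Q(\cdot,y)$ is
bounded by $Ce(y)$ and is $Ce(y)/t$-Lipschitz. Define
\[
(U\zeta)(x)=\sum_{y\in B(x,4t)}\zeta(\ad(x,y))\,e(y),\qquad K_t=UU^* .
\]
For an address $\alpha=(\tau,u)$, the definition of $m$ gives
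$\|U1_\alpha\|^2\le1/V(y_\tau)$. Summing over $u\in B(y_\tau,4t)$ and over
$\tau$, we get $\tr K_t\le Cp(8t)$. The same bound follows for
$\tr A_t=\|W_t\|_2^2$. By Cauchy--Schwarz and \eqref{e:doubling},
\[
\sum_\alpha\ip{U1_\alpha}{\xi}^2
\le\sum_x\xi(x)^2\sum_{y\in B(x,4t),\ e(y)>0}\frac1{V(y)}\le C\|\xi\|^2,
\]
so $\|K_t\|\le C$. The two kernels are
\[
A_t(x,\tilde x)=\sum Q(x,y)\otimes Q(\tilde x,\tilde y),\qquad
K_t(x,\tilde x)=\sum e(y)e(\tilde y),
\]
where both sums are over the pairs $(y,\tilde y)$ with
$\ad(x,y)=\ad(\tilde x,\tilde y)$.

Suppose that such a pair gives a non-zero term of $A_t(x,\tilde x)$. Then
$d(x,y)<3t$ and $\tilde x_1=\iota_{y_1\tilde y_1}(x_1)$. So $(x,\tilde x)$ is
$5t$-coherent, which proves (c). A path in $X^{2k}$ reads the same labels in
all coordinates. Hence the equality of addresses persists along every path of
length at most $2a$ from $(x,\tilde x)$. It follows that on $B(z,a)$ the
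kernel $A_t$ is a sum over one fixed set of pairs $(y,\tilde y)$, all of which
appear in $K_t(z)$. Each term is $Ce(y)e(\tilde y)/t$-Lipschitz, and (d)
follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:descent}]
The weights $\pi_t=t^2/(Rp(8t))$ sum to $1$. Put $\Lambda=(\kappa R)^{1/3}$
and
\[
\Phi=\sum_t\pi_t\Psi_t,\qquad A=\sum_t\pi_tA_t,\qquad
\nu=N(\Phi,I+\Lambda A).
\]
By Lemma~\ref{L:scale}(d), the kernel of $A$ has the majorant
$C(\sum_t\pi_tK_t/t)^2$. Since $\tr(K_tK_u)\le Cp(8t)$, its mass is at most
\[
C\sum_{t\le u}\frac{\pi_t\pi_u\,p(8t)}{tu}
=\frac CR\sum_u\pi_u\sum_{t\le u}\frac tu\le\frac CR .
\]
Identify $X$ with the diagonal of $X^{2k}$, which is a $G$-invariant union of
components, and extend each $\Xi_t$ by zero. Define a function on $X^{2k}$ by
\[
\Psi^\flat=\sqrt2\,\Big(\Lambda A\oplus\bigoplus_t\sqrt{\pi_t/\Lambda}\;\Xi_t\Big).
\]
It is smooth at radius $a$, with mass at most
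$C(\Lambda^2/R+\kappa/\Lambda)\le C(\kappa^2/R)^{1/3}$.

Let $g$ and $g^{-1}$ have range $a$, and let $v=g\Phi-\Phi$. By
Lemma~\ref{L:scale}(b) and Cauchy--Schwarz, for every $\xi$,
\[
\ip v\xi^2\le\ip{A\xi}{\xi}\sum_t\pi_t\|g\Xi_t-\Xi_t\|^2 .
\]
Taking $\xi=(I+\Lambda A)^{-1}v$ shows that
$\ip{(I+\Lambda A)^{-1}v}{v}\le\Lambda^{-1}\sum_t\pi_t\|g\Xi_t-\Xi_t\|^2$.
Lemma~\ref{L:gauss}(b) now gives
\begin{equation}\label{e:flat}
\Aff(g\nu,\nu)\ge\exp\big(-\|g\Psi^\flat-\Psi^\flat\|^2/8\big).
\end{equation}

It remains to compare $\nu$ with $\gamma=N(\Psi,I)$. By
Lemma~\ref{L:scale}(a),(c), the quantity $M$ of Lemma~\ref{L:gauss}(c)
satisfies
\[
M\le1+b^2\kappa+C\Lambda b^2/R\le Cb^2(1+\kappa+1/R).
\]
Let $n=n(r)$, $m=n(a)$ and $F=\sqrt{d\nu/d\gamma_0}$, and put
$\sigma=\ip{\mathcal P^mF}{F}$. By \eqref{e:koopman} and \eqref{e:flat},
\[
\sigma\ge e^{-m\I(\Psi^\flat,a)}\ge\mathbb P(g_m=1)\ge|S|^{-m}.
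\]
Let $F_0$ be the restriction of $F$ to the set
$\{\log(d\nu/d\gamma)\le CMm\}$. By Lemma~\ref{L:gauss}(c), we can choose $C$
so that $\|F-F_0\|\le\sigma/4$. Then $\ip{\mathcal P^mF_0}{F_0}\ge\sigma/2$.
Also $\sqrt{d\gamma/d\gamma_0}\ge e^{-CMm/2}F_0$ pointwise. Since $\mathcal P$
preserves positivity, Lemma~\ref{L:gauss}(a) and \eqref{e:jensen} give
\[
e^{-n\I(\Psi,r)}\ge e^{-CMm}\ip{\mathcal P^nF_0}{F_0}
\ge e^{-CMm}(\sigma/2)^{n/m}.
\]
Take logarithms and divide by $n$.
\end{proof}

\section{The divergent case}\label{s:div}

\begin{proof}[Proof of Theorem~\ref{T:main}(a)]
Let $a_i=2^{100^i}$ and $u_i=1/h(a_i^3)$. The sequence $u_i$ is
non-increasing. The terms of $\sum r/P(r)$ with $a_i^3\le r<a_{i+1}^3$ add up
to at most $Cu_i$, so $\sum u_i=\infty$. Since $p=O(P)$, we also have
$R(a_i,a_i^2)\ge cu_i$.

Fix a large integer $T$. Put $i_0=T$, and let $i_s$ be the least index for
which
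\[
\sum_{i_{s-1}<i\le i_s}u_i\ge T2^{-s}.
\]
By minimality this sum is at most $T2^{-s}+u_{i_s}$, so
$\sum_su_{i_s}=\infty$. Hence there are arbitrarily large $J$ with
$u_{i_{J+1}}\ge J^{-2}$. For such $J$, monotonicity gives
$i_s-i_{s-1}\le1+T2^{-s}J^2$ for $s\le J$, and so $i_J\le3TJ^2$.

Let $r_s=a_{i_s+1}$. Proposition~\ref{P:maps} provides a
$(\kappa_J,r_J)$-smooth function $\Psi^{(J)}$ with
$-\log\rho(G)\le\I(\Psi^{(J)},r_J)$. As $h(12r_J)\le J^2$, we may take
$\kappa_J=CJ^3\log^2r_J$, and then
\[
\log(T\kappa_J)\le CTJ^2 .
\]
For $s=J,\dots,1$, apply Proposition~\ref{P:descent} to $\Psi^{(s)}$ with
\[
a=r_{s-1},\qquad b=a_{i_s}^2,\qquad r=r_s=b^{50}.
\]
Here $R\ge cT2^{-s}$. We obtain a $(\kappa_{s-1},r_{s-1})$-smooth function
$\Psi^{(s-1)}$ with
\[
\log(T\kappa_{s-1})\le\tfrac23\log(T\kappa_s)+Cs .
\]
If $J$ is large enough in terms of $T$, it follows that
$\log(T\kappa_s)\le C(s+1)+(3/2)^s$ for all $s\le J$. In particular
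$\kappa_0\le C/T$. Since $b\ge a_{T+s}$, we also have $1+\kappa_s+1/R\le b$ at
every step. So step $s$ contributes an error of at most
$C/r_{s-1}\le C/a_{T+s}$ to the rate. Summing these errors and using
\eqref{e:trivial}, we find
\[
-\log\rho(G)\le\I(\Psi^{(0)},r_0)+\sum_{s\ge1}\frac C{a_{T+s}}\le\frac CT .
\]
The constant does not depend on $T$. Thus $\rho(G)=1$, and $G$ is amenable.
\end{proof}

\section{A family of groups acting on trees}\label{s:trees}

From now on all constants are absolute. Let $L_-$ and $L_+$ be two copies of
$\Alt(6)\times\Alt(8)$, and let $F=L_-*L_+$. Word lengths refer to the letters
$L_-\cup L_+$.

For $q\in\{3,4\}$, let $Y=Y^-\sqcup Y^0\sqcup Y^+$, where each part has $q$
elements. Fix surjections $\sigma_\pm:L_\pm\to\Alt(Y\setminus Y^\pm)$. For
$Y'\subset Y$ and $l\in F$, let $l_{Y'}\in F^Y$ equal $l$ on $Y'$ and $1$
elsewhere. Define a homomorphism
\[
\psi_q:F\to F^Y\rtimes\Alt(Y),\qquad
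\psi_q(l)=l_{Y^\pm}\,\sigma_\pm(l)\quad\text{for }l\in L_\pm .
\]
The coordinates of $\psi_q(g)$ in $F^Y$ are the {\bf sections} of $g$.

\begin{lemma}\label{L:onto}
The map $\psi_q$ is surjective. The sections of a word of length $n$ have
length at most $\lceil n/3\rceil$.
\end{lemma}

\begin{proof}
Choose $l\in L_-$ and $l'\in L_+$ so that $\sigma_-(l)$ and $\sigma_+(l')$
preserve $Y^0$ and induce non-commuting transpositions on it. Then $l_{Y^-}$
and $l'_{Y^+}$ commute with each other and with both permutations. So
$\psi_q([l,l'])$ is a $3$-cycle of $Y^0$ with trivial sections. Its conjugates
under $\psi_q(L_\pm)$ generate $\Alt(Y\setminus Y^\pm)$. Hence the image
contains $\Alt(Y)$, and therefore also $l_{Y'}$ for every letter $l$ and every
set $Y'$ of size $q$. Take commutators, using two such sets that meet in one
point. Since $L_\pm$ is perfect, we obtain $L_\pm$ in each single coordinate.

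For the second claim, follow a point of $Y$ along the word. Its section gains
a letter of $L_\pm$ only while the point is in $Y^\pm$, and that letter does
not move the point. Passing between $Y^-$ and $Y^+$ takes at least two further
letters.
\end{proof}

Given $\omega=(q_1,q_2,\dots)$, let $Y_j$ be the set $Y$ for $q=q_j$. The maps
$\psi_{q_1},\psi_{q_2},\dots$ define an action of $F$ on
$Y_1\times Y_2\times\cdots$: an element permutes the first symbol, and its
section acts on the rest. Let $G_\omega$ be the resulting permutation group.
By Lemma~\ref{L:onto},
\begin{equation}\label{e:wreath}
G_\omega=G_{\omega'}^{Y_1}\rtimes\Alt(Y_1),\qquad\omega'=(q_2,q_3,\dots).
\end{equation}
Since both values of $q$ occur infinitely often, every non-trivial letter acts
non-trivially, for $\omega$ and for all its shifts. All orbits are dense, so
$G_\omega$ acts faithfully on each of them. Let $\Gamma_\omega$ be the
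Schreier graph of one orbit.

\begin{lemma}\label{L:geometry}
The graph $\Gamma_\omega$ is doubling, and $p(r)\le Cr^2\beta_j$ for
$3^j\le r<3^{j+1}$.
\end{lemma}

\begin{proof}
Write a vertex as $vw$, where $v$ has length $j$. There are $9^j\beta_j$
choices of $v$. A word of length at most $3^j$ has a section of length at most
$1$ at $v$. This has two consequences. First,
$|B(vw,3^j)|\le C9^j\beta_j$. Second, whether such a word fixes $vw$ depends
only on $v$ and on the set of letters that fix $w$. So $p(r)\le C9^j\beta_j$
when $2r+1\le3^j$, which gives the complexity bound.

We claim that any $vw$ and $v'w$ are at distance at most $3^j-1$. Suppose that
this holds for $j$. When the first $j$ symbols all lie in the parts $Y^\pm$,
the group $L_\pm$ can move the next symbol freely within
$Y_{j+1}\setminus Y_{j+1}^\pm$, without changing any other symbol. Two such
moves give that symbol any desired value. The first $j$ symbols have to be
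reset three times, for a total of at most $3(3^j-1)+2=3^{j+1}-1$ steps. This
proves the claim. Hence $|B(vw,3^j)|\ge9^j\beta_j$, and doubling follows.
\end{proof}

\section{Spectral gaps and the convergent case}\label{s:gap}

For a quotient $K$ of $F$, let $P_\pm$ be the projection onto the
$L_\pm$-invariant vectors of $\ell^2(K)$. Let $\gap(K)$ be the bottom of the
spectrum of $\Delta=2-P_--P_+$. Then $\gap(K)=1-\|P_-P_+\|$, and $K$ is
amenable if and only if $\gap(K)=0$.

Throughout this section $H=K^Y\rtimes\Alt(Y)$, viewed as a quotient of $F$
through $\psi_q$. We compare $\gap(H)$ with $\gap(K)$ in both directions.

\begin{lemma}\label{L:upper}
Let $u(K)=-\log(1-\gap(K))$. If $u(H)>0$, then $u(K)>0$ and
\[
\frac1{u(H)}\ge\frac3q\Big(\frac1{u(K)}+c\Big).
\]
\end{lemma}

\begin{proof}
Take real unit vectors $\xi_0,\xi_s\in\ell^2(K)$ at angle $s$, invariant under
$L_-$ and $L_+$ respectively. Let $\xi_\theta$ denote the arc of unit vectors
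joining them. The representation $\ell^2(K)^{\otimes Y}$ of $H$ is contained
in the regular one. In it, the tensor with $\xi_0$ on $Y^-$ and $\xi_{2s/3}$
elsewhere is $L_-$-invariant. The tensor with $\xi_s$ on $Y^+$ and $\xi_{s/3}$
elsewhere is $L_+$-invariant. Their inner product is $\cos^{3q}(s/3)$.

Put $f(s)=-\log\cos s$ and optimize over the two vectors. We get
$u(H)\le3qf(s/3)$, where now $f(s)=u(K)$. The Taylor coefficients of $f$ are
non-negative, so $9f(s/3)\le f(s)-cs^4$. Indicator functions of the images of
$L_\pm$ show that $\cos s\ge1/|L_-|$, so $f(s)\le Cs^2$. Hence
$u(H)\le\frac q3(u(K)-cu(K)^2)$, and the lemma follows.
\end{proof}

For the opposite bound, we first enlarge $\psi_q(L_\pm)$ to the finite group
\[
\hat L_\pm=L_\pm^{Y^\pm}\times\Alt(Y\setminus Y^\pm).
\]
Let $\hat P_\pm$ be the projection onto its invariant vectors in $\ell^2(H)$,
and put
\[
\hat\Delta=2-\hat P_--\hat P_+,\qquad Q_\pm=P_\pm-\hat P_\pm .
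\]
Note that $Q_\pm$ is a projection.

\begin{lemma}\label{L:model}
If $\gap(K)>0$, then $\hat\Delta$ is invertible, and
\[
\|\hat\Delta^{-1}\|\le\frac3{q\gap(K)}+C,\qquad\|Q_\pm\hat\Delta^{-1}\|\le C .
\]
\end{lemma}

\begin{proof}
Let $e_y^\pm$ be the average over the copy of $L_\pm$ in coordinate $y$. Then
$\hat P_\pm$ is the product of the $e_y^\pm$ for $y\in Y^\pm$ and the average
over $\Alt(Y\setminus Y^\pm)$. On $\ell^2(H)$ we have
\[
D:=\sum_y(2-e_y^--e_y^+)\ge3q\gap(K).
\]
Let $\Pi_y$ be the average over
$M_y=L_-^{Y\setminus\{y\}}\rtimes\Alt(Y\setminus\{y\})$, and let $Z$ be the
projection onto the kernel of $\sum_y\Pi_y$. Whether or not $y\in Y^-$, we
have $\hat L_-=\psi_q(L_-)(\hat L_-\cap M_y)$. Therefore $Q_-\Pi_y=0$, and
$Q_-=Q_-Z$.

The reflections $2e_y^\pm-1$ and the group $\Alt(Y)$ define a representation
of the virtually abelian group $D_\infty^Y\rtimes\Alt(Y)$, where $D_\infty$ is
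the infinite dihedral group. The operators $\hat\Delta$, $D$ and $Z$ come from
fixed elements of its group algebra. By the symmetry between the two signs, it
is enough to prove that in every irreducible unitary representation of this
group:
\begin{enumerate}
\item[(i)] $\|Z\xi\|\le C\|\hat\Delta\xi\|$ for all $\xi$;
\item[(ii)] if $D\ge x>0$, then $\hat\Delta\ge(9/x+C)^{-1}$.
\end{enumerate}

Every irreducible representation is contained in one of the following induced
representations on $\ell^2(\Alt(Y))\otimes(\mathbb C^2)^{\otimes Y}$, with
parameter $\theta\in[-\pi/2,\pi/2]^Y$. Think of particles $i\in Y$, each with
a state in $\mathbb C^2$, placed on the sites $Y$ by an even permutation.
Write $v(s)=(\cos s,\sin s)$. If particle $i$ is at $y$, then $e_y^-$ projects
its state onto $v(0)$, and $e_y^+$ projects it onto $v(\theta_i)$. Note that
$Z$ does not depend on $\theta$.

A vector in the kernel of $\hat\Delta$ is $\Alt(Y)$-invariant, and so is fixed
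by all the $e_y^\pm$. If it is non-zero, then $\theta=0$, and it is a multiple
of the constant vector $\Omega$ with all states equal to $v(0)$. By
compactness and perturbation theory, there are $\eps,\delta>0$, with $\eps$ as
small as we like, such that the following holds. For $|\theta|>\eps$ we have
$\hat\Delta\ge\delta$. For $|\theta|\le\eps$ the lowest eigenvalue
$\eta(\theta)$ is simple, and all others are at least $\delta$. Both
$\eta(\theta)$ and its unit eigenvector $\Omega(\theta)$ are smooth in
$\theta$, with $\Omega(0)=\Omega$.

Suppose that only one coordinate $\theta_i=s$ is non-zero. Give the other
particles the state $v(0)$. Give particle $i$ the state $v(s/6)$, $v(s/2)$ or
$v(5s/6)$, according as it lies in $Y^-$, $Y^0$ or $Y^+$. At each site, one of
the reflections $2\hat P_\pm-1$ adds $s/3$ to this angle, and the other
subtracts $s/3$. So we have an eigenvector with eigenvalue $1-\cos(s/3)$, and
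for small $s$ it is $\Omega(\theta)$ up to a scalar. Its part with particle
$i$ at $y$ is fixed by $\Pi_y$. Thus $Z\Omega(\theta)$ vanishes on the
coordinate axes. Moreover $\eta$ is even in each $\theta_i$, as we see by
reflecting the state of particle $i$. Hence
\[
\eta(\theta)=|\theta|^2/18+O(|\theta|^4),\qquad
\|Z\Omega(\theta)\|=O(|\theta|^2).
\]
This proves (i).

For (ii), we may assume that our subrepresentation contains $\Omega(\theta)$,
since otherwise $\hat\Delta\ge\delta$ on it. The vector with states
$v(\theta_i/2)$ is an eigenvector of $D$ with eigenvalue
$\sum_i(1-\cos\theta_i)$. It is not orthogonal to $\Omega(\theta)$, so this
eigenvalue occurs in the subrepresentation. Therefore $x\le|\theta|^2/2$, and
$1/\eta(\theta)\le18/|\theta|^2+C\le9/x+C$.
\end{proof}

\begin{proposition}[Series law]\label{P:series}
If $\gap(K)>0$, then
\[
\frac1{\gap(H)}\le\frac3{q\gap(K)}+C .
\]
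\end{proposition}

\begin{proof}
By Lemma~\ref{L:onto}, the elements of $\hat L_\pm$ are words of bounded
length in the generators of $H$, and the bound does not depend on $K$. Hence
$Q_\pm\le\hat\Delta\le C\Delta$. So $\Delta$ is invertible, and
$\|\Delta^{-1/2}Q_\pm\|\le C$. With $Q=Q_-+Q_+=\hat\Delta-\Delta$, the
resolvent identity gives
\[
\Delta^{-1}=\hat\Delta^{-1}+\hat\Delta^{-1}Q\hat\Delta^{-1}
+\hat\Delta^{-1}Q\Delta^{-1}Q\hat\Delta^{-1}.
\]
Since $Q_\pm=Q_\pm^2$, the second term has norm at most
$\sum_\pm\|Q_\pm\hat\Delta^{-1}\|^2$. The third has norm at most
$\big(\sum_\pm\|\Delta^{-1/2}Q_\pm\|\,\|Q_\pm\hat\Delta^{-1}\|\big)^2$. Now
apply Lemma~\ref{L:model}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:family}]
If $\gap(G_\omega)>0$, then iterating Lemma~\ref{L:upper} along
\eqref{e:wreath} gives
\[
\frac1{\gap(G_\omega)}\ge\frac1{u(G_\omega)}\ge c\sum_{j\ge0}\frac1{\beta_j}.
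\]
In particular, the gap is zero when the series diverges.

For the converse, fix $J$. Put $H_J=F$ and
$H_{j-1}=H_j^{Y_j}\rtimes\Alt(Y_j)$. The free product $F$ is not amenable, so
Proposition~\ref{P:series} gives
\[
\frac1{\gap(H_0)}\le\frac1{\beta_J\gap(F)}+C\sum_{j<J}\frac1{\beta_j}
\le C\sum_{j\ge0}\frac1{\beta_j}.
\]
The group $G_\omega$ is a quotient of $H_0$. A word of length at most $3^J$
has sections of length at most $1$ on level $J$, and non-trivial letters act
non-trivially. So such a word is trivial in $G_\omega$ only if it is trivial
in $H_0$. Thus any finitely supported function on $G_\omega$ lifts, for large
$J$, to a function on $H_0$ with the same Rayleigh quotient. The bound
therefore holds for $G_\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(b)]
Let $m_j=\min(jh(3^j),j^2)$ for $j\ge1$. This sequence is non-decreasing, and
$\sum1/m_j<\infty$ by Cauchy condensation. Choose $q_j=4$ if
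$\frac43\beta_{j-1}\le m_j$, and $q_j=3$ otherwise. Then $\beta_j\le m_j$ for
all $j\ge1$. If $q_j=3$, then $\beta_j>\frac34m_j$, while the values $\beta_j$
with $q_j=4$ grow geometrically. Hence $\sum1/\beta_j<\infty$. Together with
$\beta_j\le j^2$, this shows that both values of $q$ occur infinitely often.

By Theorem~\ref{T:family}, the group $G_\omega$ is not amenable. By
Lemma~\ref{L:geometry}, its faithful Schreier graph $\Gamma_\omega$ is
doubling and has complexity $O(r^2h(r)\log r)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Amir et~al.(2013)]{AAV13}
G.~Amir, O.~Angel and B.~Vir\'ag (2013).
Amenability of linear-activity automaton groups.
{\em J. Eur. Math. Soc.} 15, 705--730.

\bibitem[Amir et~al.(2025)]{AAV25}
G.~Amir, O.~Angel and B.~Vir\'ag (2025).
Amenability of quadratic automaton groups.
{\em Groups Geom. Dyn.} 19, 169--185.

\bibitem[Bartholdi and Grigorchuk(2000)]{BG}
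L.~Bartholdi and R.~I. Grigorchuk (2000).
On the spectrum of Hecke type operators related to some fractal groups.
{\em Proc. Steklov Inst. Math.} 231, 1--41.

\bibitem[Bartholdi and Vir\'ag(2005)]{BV}
L.~Bartholdi and B.~Vir\'ag (2005).
Amenability via random walks.
{\em Duke Math. J.} 130, 39--56.

\bibitem[Chornyi et~al.(2020)]{CJN}
M.~Chornyi, K.~Juschenko and V.~Nekrashevych (2020).
On topological full groups of $\Z^2$-actions.
{\em Groups Geom. Dyn.} 14. arXiv:1602.04255.

\bibitem[Elek and Monod(2013)]{EM}
G.~Elek and N.~Monod (2013).
On the topological full group of a minimal Cantor $\Z^2$-system.
{\em Proc. Amer. Math. Soc.} 141, 3549--3552.

\bibitem[Juschenko and Monod(2013)]{JM}
K.~Juschenko and N.~Monod (2013).
Cantor systems, piecewise translations and simple amenable groups.
{\em Ann. of Math.} 178, 775--787.

\bibitem[Juschenko et~al.(2016)]{JNS}
K.~Juschenko, V.~Nekrashevych and M.~de~la Salle (2016).
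Extensions of amenable groups by recurrent groupoids.
{\em Invent. Math.} 206, 837--867.

\bibitem[Kaimanovich(2005)]{Kai}
V.~A. Kaimanovich (2005).
``M\"unchhausen trick'' and amenability of self-similar groups.
{\em Internat. J. Algebra Comput.} 15, 907--937.

\bibitem[Kesten(1959)]{Kes}
H.~Kesten (1959).
Full Banach mean values on countable groups.
{\em Math. Scand.} 7, 146--156.

\bibitem[Kleinberg and Tardos(2002)]{KT}
J.~Kleinberg and \'E.~Tardos (2002).
Approximation algorithms for classification problems with pairwise
relationships: metric labeling and Markov random fields.
{\em J. ACM} 49, 616--639.

\bibitem[Matte~Bon(2014)]{MB}
N.~Matte~Bon (2014).
Subshifts with slow complexity and simple groups with the Liouville property.
{\em Geom. Funct. Anal.} 24, 1637--1659.

\bibitem[Matte~Bon et~al.(2023)]{MBNZ}
N.~Matte~Bon, V.~Nekrashevych and T.~Zheng (2023).
Liouville property for groups and conformal dimension.
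arXiv:2305.14545.

\bibitem[Nash-Williams(1959)]{NW}
C.~St.~J.~A. Nash-Williams (1959).
Random walk and electric currents in networks.
{\em Proc. Cambridge Philos. Soc.} 55, 181--194.

\bibitem[OpenAI(2026)]{OAI}
OpenAI (2026).
An infinite finitely presented simple amenable group.
Preprint, \texttt{github.com/openai/math}.

\bibitem[Voiculescu(1979)]{Voi}
D.~Voiculescu (1979).
Some results on norm-ideal perturbations of Hilbert space operators.
{\em J. Operator Theory} 2, 3--37.

\bibitem[Wilson(2004)]{Wil}
J.~S. Wilson (2004).
On exponential growth and uniformly exponential growth for groups.
{\em Invent. Math.} 155, 287--303.

\end{thebibliography}

\end{document}
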